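\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\renewcommand{\thesection}{\Roman{section}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cA}{\mathfrak{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\su}{\mathsf{u}}

\begin{document}

\title{Nuclearity, Pressure and Split Property for Reflection Positive Quantum Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

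\begin{abstract}
We prove that a continuum limit of a reflection positive lattice field theory, in any
dimension, has the following properties whenever its partition function in one periodic
box stays finite: (a) the Buchholz--Wichmann maps are $p$-nuclear for all $p>0$; (b) the
logarithm of their nuclearity index per unit volume is asymptotically at most
$\beta P(\beta)$, where $P$ is the thermodynamic pressure of the interacting theory, plus a
term that vanishes with the entropy density at zero temperature. Neither a mass gap nor a
small coupling is assumed. As an application, (c) the real-time local algebras of the
continuum $\phi^4_3$ model satisfy the nuclearity condition, with Stefan--Boltzmann
growth, for all values of the coupling and the mass parameter.
\end{abstract}

\section{Introduction}

Local quantum physics describes a theory by von Neumann algebras $\cA(\cO)$ attached to
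regions of spacetime, together with a Hamiltonian $H\ge0$ and a vacuum vector $\Omega$ in a
Hilbert space $\cF$. Locality and positivity of the energy place no limit on the number of
degrees of freedom in a bounded region. Following Haag and Swieca \cite{hs}, Buchholz and
Wichmann \cite{bw} imposed such a limit through the \emph{nuclearity condition}. Let
$\cO_r$ be the double cone over the cube $[-r,r]^s$, where $s$ is the dimension of space.
The condition asks that the maps
\begin{equation}\label{theta}
\Theta_{\beta,r}:\cA(\cO_r)\to\cF,\qquad \Theta_{\beta,r}(A)=e^{-\beta H}A\Omega
\end{equation}
be nuclear, and that their \emph{nuclearity index} $\nu_{\beta,r}=\|\Theta_{\beta,r}\|_1$
be at most $\exp(cr^s\beta^{-n})$ for large $r$ and small $\beta$ (the terms are explained
in Sec.~\ref{nuc}). It implies the split property \cite{bdf} and the existence of
equilibrium states \cite{bj}.

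The condition comes from a comparison with thermodynamics. For a system enclosed in a box,
the index is trivially at most $\tr e^{-\beta H}$. One expects the same in infinite
volume, up to boundary terms, and therefore reads $\nu_{\beta,r}$ as a partition function
and $-\beta^{-1}\log\nu_{\beta,r}$ as a free energy \cite{bw,dh,few}. This comparison is
only heuristic: $H$ has continuous spectrum, and the local algebras are not those of any
system in a box.

Nuclearity has instead been checked by explicit computation. This was done for free fields
in Minkowski space \cite{bw,bp}, and on static spacetimes by Verch \cite{v} for scalar
fields and by D'Antoni and Hollands \cite{dh} for Dirac fields. Related estimates exist for
two-dimensional models with factorizing $S$-matrix \cite{le}. The closest precursor of the
present work is the theorem of Buchholz, D'Antoni and Longo \cite{bdl} that nuclearity of a
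conformal net follows from the trace class property of its conformal Hamiltonian (see also
\cite{cf}). There the passage from finite to infinite volume is provided by a conformal
map. For two-dimensional models the split property can also be inherited from free fields
through the local Fock property \cite{sum}, but this route is closed already for
$\phi^4_3$ \cite{eck}.

In this paper we turn the comparison with thermodynamics into a theorem, for interacting
theories without conformal symmetry. We consider continuum limits of reflection positive
lattice systems, a class that contains scalar fields, sigma models and Wilson's gauge
theories. Let $Z(\beta,L)$ be the partition function in a periodic box of side $L$, with
the energy density of the infinite system normalized to zero. Our only dynamical
assumption is that $Z(\beta,1)$ is finite for all $\beta>0$. We show that the maps
\eqref{theta} are then $p$-nuclear for every $p>0$, that
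\begin{equation}\label{intro1}
\log\nu_{\beta,r}\le c\,r^s\,[1+\log Z(\beta/2,1)]\qquad(\beta\le1\le r),
\end{equation}
and that
\begin{equation}\label{intro2}
\limsup_{r\to\infty}\frac{\log\nu_{\beta,r}}{(2r)^s}\le\beta P(\beta)+2\sigma_0 .
\end{equation}
Here $P(\beta)=\lim_L(\beta L^s)^{-1}\log Z(\beta,L)$ is the pressure, and $\sigma_0$ is the
entropy density at zero temperature. If the third law $\sigma_0=0$ holds, then
\eqref{intro2} is the bound suggested by the heuristic argument, with the true pressure and
no loss in the constant.

We apply this to the continuum $\phi^4_3$ model and its real-time local algebras. The
result is $\nu_{\beta,r}\le\exp[c(r/\beta)^2]$ for all values of the parameters, so that the
critical point and the two-phase region are included. For large mass parameter we also
prove $\sigma_0=0$.

The proof uses the chessboard estimate \cite{fils} to replace infinite space by a torus that
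carries $2^s$ reflected copies of the region. On this torus the transfer operators in all
directions are of trace class, so that correlations across each reflection plane have
nearly finite rank. Low rank across each plane forces low rank for a single copy. This is
an approximate form of a rank inequality in \cite{chlw}, which we prove by the maximal
volume principle \cite{gt}. A further argument takes the $2^s$-th root of the resulting
count of states, and this produces the exact pressure.

We do not prove a lower bound matching \eqref{intro2}, and we treat only bosonic systems in
flat spacetime. For gauge theories our result is conditional, since we do not verify the
finiteness of $Z$.

Section~\ref{review} fixes the framework. The general theorem (Thm.~\ref{main}) is proved
in Section~\ref{nuclearity}, and its application to $\phi^4_3$ (Thm.~\ref{phi4}) in
Section~\ref{model}. Section~\ref{split} concerns the split property. Two estimates
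specific to $\phi^4_3$ are proved in the Appendix.

\medskip
{\it Notations and conventions:} Distances are measured in the maximum norm $|x|$, and $x_0$
is the Euclidean time. For operators between Hilbert spaces, $\|\cdot\|_p$ is the Schatten
(quasi)norm. A contraction is an operator of norm at most one. The positive constants $c,C$
may change from line to line and never depend on the lattice spacing, unless we say so.

\section{Review of lattice fields and their continuum limits}\label{review}

\subsection{Lattice systems}

A \emph{lattice system} on $a\mathbb Z^{s+1}$ assigns variables, with values in
$\sigma$-finite measure spaces, to the sites and possibly to the links and higher cells.
The lattice translations and the reflections in the lattice planes $x_j=\text{const}$ act
on configurations and preserve the product measure. A reflection does not change the
variables in its plane. The Boltzmann weight is a product over the elementary cubes of
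strictly positive functions of the variables on the closed cube, and this family of
functions is invariant under the above transformations.

We use rectangular tori $\T$ whose periods $L_j$ are even multiples of $a$. We write
$Z_\T[F]$ for the unnormalized integral of an observable $F$, and assume that
$Z_\T=Z_\T[1]$ is finite. The transfer operator in direction $j$ is symmetric. We write its
even powers as $e^{-\ell H_j}$, where $\ell$ is the distance covered, so that
$Z_\T=\tr e^{-L_jH_j}$. Since Schatten norms decrease with their index,
\begin{equation}\label{mono}
|\T|^{-1}\log Z_\T\ \text{ is nonincreasing in each period.}
\end{equation}
We assume that its limit for large tori is finite, and normalize the weights so that this
limit is zero. Then $Z_\T\ge1$ for every $\T$.

Let a box tile $\T$ by reflections, with an even number of copies in each direction and
$\#$ copies in all. For $F$ supported in the box, let $\theta_tF$ be its image in the
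$t$-th copy, each reflection being combined with complex conjugation. Conditionally on the
variables in a reflection plane and its antipode, the two halves of $\T$ are independent.
This gives reflection positivity, and hence the \emph{chessboard estimate} \cite{fils}
\begin{equation}\label{chess}
\Big|Z_\T\Big[\prod_t\theta_tF_t\Big]\Big|\le\prod_t[F_t]_\T,\qquad
[F]_\T=Z_\T\Big[\prod_t\theta_tF\Big]^{1/\#}.
\end{equation}
The estimate also holds if the box wraps around some directions and is reflected only in
the others. Expanding multilinearly, one sees from \eqref{chess} that $[\,\cdot\,]_\T$ is
a seminorm. With $2m$ copies in a given direction, $[F]_\T^\#$ has the form
$\tr(\mathcal S^*\mathcal S)^m$. Therefore $[F]_\T$ does not increase when the number of
copies grows.

\subsection{Continuum limits}

Consider a sequence of lattice systems with spacings $a_n\to0$, and cubic tori of side
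$M_n\to\infty$. We assume that $1/a_n$ and $M_n$ are integers, and that any given integer
divides both for large $n$. Boxes with rational sides can then be used in \eqref{chess} for
large $n$. Let $H_{n,L}$ be the generator in the time direction for spatial periods $L$,
and put
\[
Z(\beta,L)=\limsup_{n\to\infty}\tr e^{-\beta H_{n,L}} .
\]

\begin{defn}
The sequence is \emph{stable} if $Z(\beta,1)<\infty$ for all $\beta>0$.
\end{defn}

For a stable sequence, \eqref{mono} shows that
\[
\beta P(\beta)=\lim_{L\to\infty}L^{-s}\log Z(\beta,L)
\]
exists for rational $\beta$. This function is convex, so it extends continuously to all
$\beta>0$. We set $\sigma_0=\limsup_{\beta\to\infty}\beta P(\beta)$.

\begin{defn}\label{limit}
Let $\cA$ be a von Neumann algebra on $\cF$, let $H\ge0$, and let $\Omega\in\cF$ be a unit
vector. We call $\cA$ a \emph{continuum limit localized in $[-r,r]^s$} if the following
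holds for all $A_1,\dots,A_N$ in a strongly dense subset of its unit ball. There are
contractions $A_{k,n}$, acting on the time-zero lattice variables in $[-r,r]^s$, such that
for all rational $\beta>0$, with $H_n=H_{n,M_n}$,
\[
\frac{\tr\big(e^{-(M_n-2\beta)H_n}A_{i,n}^*e^{-2\beta H_n}A_{k,n}\big)}{\tr e^{-M_nH_n}}
\longrightarrow\langle A_i\Omega|e^{-2\beta H}A_k\Omega\rangle .
\]
\end{defn}

\paragraph{Remarks.}
1) Stability follows from ultraviolet stability in the form
$\big|\log Z_{n,\T}-E_n|\T|\big|\le C_\ell|\T|$, for the unnormalized weights and all tori
with periods at least $\ell$, with $\ell>0$ arbitrary. For gauge theories, estimates of this
general type are the subject of \cite{bal}. We do not claim that they are available there
in exactly this form.

2) An operator insertion can be regarded as an ordinary observable. Let $A$ be a
Hilbert--Schmidt operator on the time-zero variables in $[-r,r]^s$. Let $\mathsf w$ be the
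product of the weights of those cubes in the layer $0\le x_0\le a$ that contain such
variables. Set
\[
F_A(\sigma)=\mathsf w(\sigma)^{-1}\int\mathsf w(\sigma')A(\sigma',\sigma)\,d\sigma',
\]
where $\sigma'$ differs from $\sigma$ only in the variables on which $A$ acts. Inserting
$F_A$ in the functional integral amounts to inserting $A$ at time zero in the trace. All
integrals below converge absolutely, because $|A(\sigma',\sigma)|$ is again a
Hilbert--Schmidt kernel.

\subsection{The $\phi^4_3$ model}

Let $s=2$, $\lambda>0$ and $\mu\in\mathbb R$. Integrals denote lattice sums with weight
$a^3$. Let $\Gamma_{\T,m}$ be the Green function of $-\Delta+m^2$ on $\T$, and
$\Gamma_{\infty,m}$ that on the infinite lattice. With
$\Sigma(\Gamma)=-3\lambda\Gamma(0)+6\lambda^2\int\Gamma^3$, the lattice action is
\cite{bfs,bd}
\begin{equation}\label{action}
\int\Big(\tfrac12(\nabla\phi)^2+\tfrac14\lambda\phi^4
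+\tfrac12\big(\mu+\Sigma(\Gamma_{\infty,1})\big)\phi^2\Big).
\end{equation}
For real $g\in C_0^\infty(\mathbb R^2)$ and rational $\tau$, put
$\phi(\tau,g)=a^2\sum_xg(x)\phi(\tau,x)$. By a \emph{$\phi^4_3$ theory} we mean any
pointwise accumulation point, as $n\to\infty$, of the expectations of the products
$\prod_le^{i\phi(\tau_l,g_l)}$ on the tori of side $M_n$. See \cite{bfs,gh} for the
regularity and non-triviality of the lattice limits.

Gaussian domination \cite{fss} gives
$\langle(\phi(\tau,g)-\phi(0,g))^2\rangle\le C_g|\tau|$. The Osterwalder--Schrader
construction therefore yields a Hilbert space $\cF$, a vacuum $\Omega$, a Hamiltonian
$H\ge0$ and unitaries $u(g)=e^{i\phi(0,g)}$. As usual \cite{gj}, $\cA(\cO)$ is the von
Neumann algebra generated by the real-time operators
\[
u(g,t)=e^{itH}u(g)e^{-itH},\qquad\{t\}\times\supp g\subset\cO,
\]
and $\cO_r=\{|t|+|x|<r\}$. It is not evident that these algebras are continuum limits in the
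sense of Def.~\ref{limit}, because real-time evolution on the lattice is not strictly
local. We return to this point in Sec.~\ref{model}.

\section{Nuclearity}\label{nuclearity}

Fix a stable sequence of lattice systems. For each $r$, let $\cA(\cO_r)$ be a continuum limit
localized in $[-r,r]^s$, and define $\Theta_{\beta,r}$ by \eqref{theta}.

\begin{thm}\label{main}
(Nuclearity) The maps $\Theta_{\beta,r}$ are $p$-nuclear for all $\beta,r,p>0$. Moreover,
for $0<p\le1$:
\begin{enumerate}
\item[(a)] There is a constant $c$, depending only on $s$, $p$ and $Z(\cdot,1)$, such that
\[
\log\|\Theta_{\beta,r}\|_p\le c\,r^s\,[1+\log Z(p\beta/2,1)]\qquad\text{for }\beta\le1\le r .
\]
\item[(b)] For every $\beta>0$,
\[
\limsup_{r\to\infty}\,(2r)^{-s}\log\|\Theta_{\beta,r}\|_p^p\le p\beta P(p\beta)+2\sigma_0 .
\]
\end{enumerate}
\end{thm}

The theorem will follow from a bound on Gram determinants on the lattice, which we now
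prepare. Fix rational numbers $0<p\le1$, $\delta\ge1$ and $0<\beta\le\delta$, and positive
integers $r,q$. Put
\[
K=2^s,\quad L=4(r+q),\quad\rho=\frac p{p+2},\quad
\cZ=Z(p\beta,L)\,Z(p\delta/2,L)\,Z(\delta,L)^{p/2}.
\]
Let $\T_0$ be the torus with time period $2\beta+2\delta$ and spatial periods $L$. It is
tiled by $2K$ copies of the box $[-\delta,\beta]\times[-r-q,r+q]^s$. For $1\le j\le s$, let
$\T_j$ be the torus obtained by narrowing this box to $|x_j|\le r+q/2$ in direction $j$. Let
$Z_*$ be the largest of the numbers $\limsup_nZ_{n,\T_j}$. We write $\theta_0$ for the
reflection in $x_0=\beta$, and $\theta_\alpha$, $\alpha\in\{0,1\}^s$, for the products of
spatial reflections.

Let $F_1,\dots,F_N$ be observables on the $n$-th lattice, supported in
$[-\delta,\beta]\times(-r-q/2,r+q/2)^s$. Define
\[
G_{ik}=\langle\theta_0F_i\cdot F_k\rangle,\qquad
\bG^j_{\mathbf{ik}}=Z_{\T_j}\Big[\prod_\alpha\theta_\alpha(\theta_0F_{i_\alpha}\cdot F_{k_\alpha})\Big].
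\]
The first expectation is taken on the large torus of side $M_n$. The multi-indices
$\mathbf i,\mathbf k$ run over $\{1,\dots,N\}^K$. We call the family \emph{normalized} if
\begin{equation}\label{normal}
|\bG^j_{\mathbf{ik}}|\le2Z_*\quad(1\le j\le s),\qquad
\|\bG^0\|_\rho\le2N^K\cZ^{2/p}.
\end{equation}

\begin{lem}\label{opform}
Suppose that
$\bG_{\mathbf{ik}}=\tr(e^{-2\delta h}\bA_{\mathbf i}^*e^{-2\beta h}\bA_{\mathbf k})$ with
contractions $\bA_{\mathbf k}$, and let $z(t)=\tr e^{-th}$. Then
\[
|\bG_{\mathbf{ik}}|\le z(2\beta+2\delta),\qquad
\|\bG\|_\rho\le N^K\big[z(p\beta)\,z(p\delta/2)\,z(\delta)^{p/2}\big]^{2/p}.
\]
\end{lem}
\begin{proof}
The first bound is H\"older's inequality. For the second, write $\bG=(UV)^*UV$. Here $V$
sends the basis vector $e_{\mathbf k}$ to the Hilbert--Schmidt operator
$\bA_{\mathbf k}e^{-\delta h/2}$, and $U(X)=e^{-\beta h}Xe^{-\delta h/2}$. We have
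$\|V\|_2^2\le N^Kz(\delta)$ and $\|U\|_p^p=z(p\beta)z(p\delta/2)$. Since
$1/2\rho=1/p+1/2$, H\"older's inequality gives $\|UV\|_{2\rho}\le\|U\|_p\|V\|_2$.
\end{proof}

\begin{lem}\label{cross}
Let $\Phi(x,y)$ be a bounded function on a product of two sets. Suppose that it is uniformly
within $\eta$ of a sum of $R\ge1$ products $f(x)g(y)$. Then there are $y_1,\dots,y_R$ such
that
\[
|\Phi(x,y)|\le2\sum_{l=1}^R|\Phi(x,y_l)|+3R\eta\qquad\text{for all }x,y .
\]
\end{lem}
\begin{proof}
Let $\Phi_0$ be the approximating function. The functions $\Phi_0(\cdot,y)$ form a bounded
subset of their span, which has dimension at most $R$. Choose among them a basis
$\Phi_0(\cdot,y_l)$ whose determinant has at least half the largest possible modulus. By
Cramer's rule, each $\Phi_0(\cdot,y)$ is a combination of this basis with coefficients of
modulus at most $2$. Replacing $\Phi_0$ by $\Phi$ costs at most $(2R+1)\eta$.
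\end{proof}

\begin{prop}\label{det}
Given $p$, $\delta$ and $\epsilon>0$, there are $q$ and $C$, independent of $\beta,r,N$,
such that every normalized family on a sufficiently fine lattice satisfies
\begin{equation}\label{detbound}
(\det G)^{1/2N}\le N^{\epsilon-1/p}\,\exp(\epsilon r^s+Cr^{s-1})\,\cZ^{1/pK}.
\end{equation}
\end{prop}

\begin{proof}
Take $q\ge4s$. Until the last step, constants depend only on $s$ and $p$.

\smallskip\noindent
\emph{Step 1: reduction to the small torus.} For an $N\times N$ matrix $X$, let
$|X|=\sum|X_{ki}|$ and $F[X]=\sum X_{ki}\,\theta_0F_i\cdot F_k$. For $K$ such matrices
$X_\alpha$, put
\[
\Psi((X_\alpha))=Z_{\T_0}\Big[\prod_\alpha\theta_\alpha F[X_\alpha]\Big],\qquad
\|X\|_\Psi=\Psi(X,\dots,X)^{1/K}.
\]
The form $\Psi$ is linear or antilinear in $X_\alpha$, according to the parity of
$\sum_j\alpha_j$. By \eqref{chess} for the spatial reflections, $\|\cdot\|_\Psi$ is a
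seminorm and
\begin{equation}\label{holder}
|\Psi((X_\alpha))|\le\prod_\alpha\|X_\alpha\|_\Psi .
\end{equation}
Let $u\in\mathbb C^N$ and $F=\sum u_kF_k$. Apply \eqref{chess} on the large torus, with $F$
in two boxes and the constant $1$ in all others. Using $Z_\T\ge1$ and the monotonicity of
$[F]_\T$, we get
\begin{equation}\label{dom}
\langle u|Gu\rangle\le[F]_{\T_0}^2=\|uu^*\|_\Psi .
\end{equation}

\smallskip\noindent
\emph{Step 2: the seminorm has nearly finite rank.} Restrict $\Psi$ to $|X_\alpha|\le1$, and
fix a spatial direction $j$. Let $x$ stand for the $X_\alpha$ with $\alpha_j=0$, and $y$
for the others. In direction $j$, the torus $\T_0$ consists of two slabs of thickness $2r+q$,
which contain the observables, and two empty gaps of thickness $q$. Hence
\[
\Psi(x,y)=\tr\big(\mathcal S(y)^*e^{-qH_j}\mathcal S(x)e^{-qH_j}\big),
\]
where $\mathcal S(x)$ is the transfer operator of a slab with its insertions. Removing the
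gaps gives the torus $\T_j$. Thus $\|\mathcal S(x)\|_2^2\le2Z_*$ by \eqref{normal}, and
likewise for $y$.

Let $Y=\max_j\tr e^{-H_j}\ge1$. The $m$-th eigenvalue of $e^{-qH_j}$ is at most $(Y/m)^q$.
Keeping only the first $m$ eigenvalues in both gaps, we see that $\Psi(x,y)$ is within
\[
\eta_m=4Z_*Y^{2q}m^{-q}
\]
of a sum of $m^2$ products. This remains true when some of the $X_\alpha$ are held fixed.

Apply Lem.~\ref{cross} for $j=1$. It restricts the variables with $\alpha_1=1$ to $m^2$
joint values. For each of these values apply the lemma for $j=2$ to the remaining variables,
and so on. After $s$ steps only $X_0$ is free. We obtain $m^{2s}$ linear functionals of
$X_0$, on whose common kernel $|\Psi|\le s(3m^2)^s\eta_m$. On this kernel, therefore,
\[
\|X\|_\Psi^K\le C_1Z_*Y^{2q}m^{-q/2}|X|^K,\qquad C_1=4s\,3^s .
\]
We now choose
\begin{equation}\label{rank}
\eta=N^{-2-1/\rho},\qquad m=\big\lceil Y^4(C_1Z_*\eta^{-K})^{2/q}\big\rceil,\qquad D=m^{2s}.
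\end{equation}
Then $\|X\|_\Psi\le\eta|X|$ on a subspace of codimension at most $D$.

Let $\mathcal B$ be the compact set of matrices $f$ with $|\tr(fX)|\le\|X\|_\Psi$ for all $X$.
By the Hahn--Banach theorem, $\|X\|_\Psi=\sup_{f\in\mathcal B}|\tr(fX)|$. By the same theorem,
each $f\in\mathcal B$ lies within $\eta$, in the norm dual to $|\cdot|$, of the annihilator of
the above subspace. Hence Lem.~\ref{cross} applies to the function $\tr(fX)$ on
$\{|X|\le1\}\times\mathcal B$. It gives $f_1,\dots,f_D\in\mathcal B$ such that, for unit
vectors $u,v$,
\begin{equation}\label{finite}
\|vu^*\|_\Psi\le2\sum_{l=1}^D|\langle u|f_lv\rangle|+3DN\eta .
\end{equation}

\smallskip\noindent
\emph{Step 3: taking the $K$-th root.} Let $s_k(f)$ denote the decreasing singular values
of $f$, and set
\[
b=\max_{f\in\mathcal B,\ k\le N}k^{1/\rho}s_k(f),\qquad B=(2N^K\cZ^{2/p})^{1/K}\ge1 .
\]
We claim that
\begin{equation}\label{root}
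b\le CD^CB .
\end{equation}
Let the maximum be attained at $(f,k)$, and let $t=s_k(f)$. If $t<N^{3/2}\eta$, then $b\le1$.
We may thus assume $t\ge N^{3/2}\eta$.

Put $k_1=\lceil k/2D\rceil$. By the definition of $b$, we have
$s_{k_1}(f_l)\le(2D)^{1/\rho}t$ for every $l$. Take the span of the first $k$ right singular
vectors of $f$, and intersect it with the orthogonal complement of the first $k_1-1$ right
singular vectors of each $f_l$. The resulting space has dimension $k'$ with
$k/2\le k'\le k$. On it,
\[
\|fv\|\ge t\|v\|,\qquad\|f_lv\|\le(2D)^{1/\rho}t\|v\| .
\]
Choose an orthonormal basis $v_1,\dots,v_{k'}$ of this space, and orthonormal vectors $u_i$,
such that $fv_i=t_iu_i$ with $t_i\ge t$.

Let $\bG'$ be the matrix with entries $\Psi((v_{j_\alpha}u_{i_\alpha}^*))$, where
$\mathbf i,\mathbf j\in\{1,\dots,k'\}^K$. It is obtained from $\bG^0$ by multiplying on both
sides with contractions, so $\|\bG'\|_\rho\le B^K$. With $X=\sum_iv_iu_i^*$, its trace is
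\[
\tr\bG'=\|X\|_\Psi^K\ge|\tr(fX)|^K\ge(k't)^K .
\]
On the other hand, \eqref{holder} and \eqref{finite} give
\[
\|\bG'\|_2^{2/K}\le\sum_{i,j}\|v_ju_i^*\|_\Psi^2
\le8D^2k'(2D)^{2/\rho}t^2+18D^2N^2\eta^2k'^2\le CD^Ck't^2 .
\]
Define $\vartheta\in(0,1)$ by $1=\vartheta/\rho+(1-\vartheta)/2$. Inserting the three bounds
into $\|\bG'\|_1\le\|\bG'\|_\rho^\vartheta\|\bG'\|_2^{1-\vartheta}$, we find
\[
(k'^{1/\rho}t)^\vartheta\le B^\vartheta(CD^C)^{1-\vartheta}.
\]
Since $k\le2k'$, this proves \eqref{root}.

\smallskip\noindent
\emph{Step 4: conclusion.} Let $1\le j\le N$ and $k=\lceil j/D\rceil$. On a subspace of
codimension at most $D(k-1)\le j-1$, all the $f_l$ have norm at most $bk^{-1/\rho}$. By
\eqref{dom}, \eqref{finite} and the minimax principle, the $j$-th eigenvalue of the positive
matrix $G$ is at most
\[
2Db(D/j)^{1/\rho}+3DN\eta\le CD^CBj^{-1/\rho}.
\]
We multiply over $j$ and use $N!\ge(N/e)^N$ and $1/\rho=1+2/p$. This gives
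\[
(\det G)^{1/N}\le CD^CN^{-2/p}\cZ^{2/pK}.
\]
It remains to bound $D$. The numbers $Z_*$ and $Y$ come from partition functions of tori
with all periods at least $1$, and in the case of $Y$ one spatial period equals $1$. By
\eqref{mono} and stability, for large $n$,
\[
\log Z_*\le C\delta(r+q)^s,\qquad\log Y\le C\delta(r+q)^{s-1},
\]
where $C$ now also depends on $Z(1,1)$, but not on $q$. Thus \eqref{rank} gives
\[
\log D\le Cq^{-1}(\log N+\delta r^s)+C_{q,\delta}\,r^{s-1}.
\]
For $q$ large enough, \eqref{detbound} follows.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{main}]
Increasing $r$ and decreasing $\beta$ slightly, we may assume that $r$ is an integer and
$\beta$ is rational. We use only the following property of $\cA(\cO_r)$.

\begin{itemize}
\item[$(*)$] Let $A_1,\dots,A_N$ lie in a suitable strongly dense subset of the unit ball. For
any choice of the parameters above, the Gram matrix of the vectors $\Theta_{\beta,r}(A_k)$
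is a limit of matrices $G$ of normalized families, on lattices with $n\to\infty$.
\end{itemize}

To verify $(*)$, approximate the $A_{k,n}$ of Def.~\ref{limit} strongly by Hilbert--Schmidt
contractions, and let $F_k$ be the corresponding observables. The matrices $\bG^j$ then have
the form in Lem.~\ref{opform}. Indeed, $\bA_{\mathbf k}$ is the product of $K$ reflected, and
possibly complex conjugated, copies of these contractions. So the family is normalized for
large $n$.

Now let $0<p\le1$. Choose a rational $p_1<p$, and $\epsilon>0$ so small that
$p(1/p_1-\epsilon)>1$. We apply Prop.~\ref{det} with $p_1$ in place of $p$. Select $A_1,A_2,\dots$
from the dense set inductively, as follows. Let $d_N$ be the supremum, over the unit ball,
of the distance from $\Theta_{\beta,r}(A)$ to the span of the
$\Theta_{\beta,r}(A_k)$ with $k<N$. Choose $A_N$ so that this distance is at least $d_N/2$.

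The $d_N$ decrease, so the $N$-th Gram determinant is at least $(d_N/2)^{2N}$. By $(*)$,
$d_N/2$ is bounded by the right side of \eqref{detbound}, and in particular $d_N\to0$. Let
$e_N$ be the Gram--Schmidt orthonormalization of the selected vectors. Then
\[
\Theta_{\beta,r}(A)=\sum_Ne_N\,\langle e_N|\Theta_{\beta,r}(A)\rangle,\qquad
|\langle e_N|\Theta_{\beta,r}(A)\rangle|\le d_N\|A\| .
\]
Hence $\|\Theta_{\beta,r}\|_p^p\le\sum_Nd_N^p<\infty$, and
\begin{multline}\label{master}
\log\|\Theta_{\beta,r}\|_p^p\le\epsilon r^s+Cr^{s-1}\\
+\frac p{p_1K}\Big[\log Z(p_1\beta,L)+\log Z(p_1\delta/2,L)+\tfrac12\log Z(\delta,L)\Big].
\end{multline}

For (a), take $\delta=1$ and a fixed $p_1\ge3p/4$, and use \eqref{mono}. For (b), note that
$L^s/K=(2r+2q)^s$. Divide \eqref{master} by $(2r)^s$ and let, in this order,
$r\to\infty$, $\epsilon\to0$, $\delta\to\infty$ and $p_1\to p$. The continuity of $P$
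removes the restriction to rational $\beta$.
\end{proof}

\section{Nuclearity of the $\phi^4_3$ model}\label{model}

\begin{thm}\label{phi4}
(Nuclearity of $\phi^4_3$) Let $\lambda>0$ and $\mu\in\mathbb R$ be arbitrary. In every
$\phi^4_3$ theory, the real-time local algebras satisfy all conclusions of
Thm.~\ref{main}. In particular, for every $p>0$ there is a constant $c$ such that
\[
\|\Theta_{\beta,r}\|_p\le\exp\big[c\,(r/\beta)^2\big]\qquad\text{for }\beta\le1\le r .
\]
If $\mu$ exceeds a constant depending on $\lambda$, then
$\limsup_{r\to\infty}(2r)^{-2}\log\nu_{\beta,r}\le\beta P(\beta)$ for all $\beta>0$.
\end{thm}

The thermodynamic input is the following estimate, proved in Sec.~\ref{appA}.

\begin{prop}\label{thermo}
The sequence \eqref{action} is stable, and $\log Z(\beta,1)\le C\beta^{-2}$ for
$\beta\le1$. If $\mu$ is large enough, then $\sigma_0=0$.
\end{prop}

We also need causality in real time on a fixed torus. For this we first remove the large
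fields. In lattice units $\varphi=a^{1/2}\phi$, the single-site potential is
$U=\frac14\lambda a\varphi^4+O(a)\varphi^2$. Let $0\le\xi\le1$ be smooth, equal to $1$ on
$[-1,1]$ and supported in $[-2,2]$. The \emph{modified model} has the potential
\[
\tilde U=\xi(a^{1/3}\varphi)\,U+\big(1-\xi(a^{1/3}\varphi)\big)\tfrac12a^{1/3}\varphi^2 .
\]
The function $\tilde U-\frac12a^{1/3}\varphi^2$ equals $a^{-1/3}v_a(a^{1/3}\varphi)$, where
the $v_a$ form a bounded set in $C_0^\infty$. Consequently
\begin{equation}\label{weak}
\tilde U=\tfrac12a^{1/3}\varphi^2+\int e^{ik\varphi}\,\varsigma(dk),\qquad
\int k^2(2+k^2)\,|\varsigma|(dk)\le Ca^{1/3}.
\end{equation}
Both potentials are bounded on $[-1,1]$, uniformly in $a$, and both exceed
$ca^{1/3}\varphi^2$ for $|\varphi|\ge a^{-1/3}$. The chessboard estimate for reflections
between sites \cite{fils} therefore gives, in both models,
\[
\operatorname{Prob}(|\varphi_x|>a^{-1/3})\le C\int_{|\varphi|>a^{-1/3}}e^{-ca^{1/3}\varphi^2}d\varphi
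\le Ce^{-ca^{-1/3}} .
\]
A fixed torus has $O(a^{-3})$ sites, and the two weights agree when no field is large. On
every fixed torus, the ratio of the two partition functions thus tends to $1$, and the
total variation distance of the two measures tends to $0$.

\begin{lem}\label{lr}
Let $H$ be the Hamiltonian of the modified model on a fixed spatial torus, and $E_0$ its lowest
eigenvalue. Define $u(g,t)$ on the lattice with this Hamiltonian. Then:
\begin{enumerate}
\item[(i)] $u(g)^*(H-E_0)u(g)\le2(H-E_0)+a^2\sum_xg(x)^2$.
\item[(ii)] $\|[u(g,t),u(g')]\|\to0$ as $a\to0$, uniformly for $t$ in compact subsets of
$\{|t|<\dist(\supp g,\supp g')\}$.
\end{enumerate}
\end{lem}

Part (ii) is a bound of Lieb--Robinson type. Such bounds are known for anharmonic lattice
Hamiltonians \cite{nrss,ls}, but here $H$ is the logarithm of a transfer matrix and is not
given as a sum of local terms. The proof is in Sec.~\ref{appB}.

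\begin{proof}[Proof of Thm.~\ref{phi4}]
By Prop.~\ref{thermo}, we only have to verify $(*)$. We do this by approximating real-time
operators with Euclidean observables.

\smallskip\noindent
\emph{Step 1: the dense set.} Consider the free group on the symbols $(g,t)$ with
$\{t\}\times\supp g\subset\cO_r$. Its full $C^*$-algebra maps onto the $C^*$-algebra
generated by the $u(g,t)$, and the open unit ball maps onto the open unit ball. By
Kaplansky's theorem, it suffices to treat polynomials $A=\sum c_\su\su$ in the symbols that
are contractions in \emph{every} unitary representation of the free group. In all our
representations the inverse of $(g,t)$ acts as $(-g,t)$, so we may write each word as
$\su=(g_1,t_1)\cdots(g_k,t_k)$.

For such a word let $r_l=r-\max\{|x|:x\in\supp g_l\}$, and let
\[
\mathcal D_\su=\{z\in\mathbb C^k:\ \beta/2>\Re z_1>\dots>\Re z_k>0,\ |\Im z_l|<r_l\}.
\]
The point $it=(it_1,\dots,it_k)$ lies in the closure of $\mathcal D_\su$. The vector
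\begin{equation}\label{vector}
e^{-(\beta-z_1)H}u(g_1)e^{-(z_1-z_2)H}u(g_2)\cdots u(g_k)\Omega
\end{equation}
is bounded and holomorphic on $\mathcal D_\su$ and continuous on its closure. At $z=it$ it
equals $\Theta_{\beta,r}(\su)$. At rational real points it is the Osterwalder--Schrader
vector of the observable $F_\su(z)=\prod_le^{i\phi(z_l,g_l)}$, with respect to the plane
$x_0=\beta$.

We pass to a subsequence along which the countably many expectations on the large tori that
are needed below converge to those of the given theory.

\smallskip\noindent
\emph{Step 2: analytic continuation on the small tori.} Place one word in each of the $2K$ boxes
of $\T_j$, each with its own variable $z$. In the modified model, the unnormalized integral of
the product of the reflected observables $F_\su(z)$ is
\begin{equation}\label{trace}
f_n=\tr\big(e^{-(2\beta+2\delta-\zeta_1+\zeta_J)H}u_1e^{-(\zeta_1-\zeta_2)H}u_2\cdots u_J\big).
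\end{equation}
Here $u_1,\dots,u_J$ are all the letters, reflected and conjugated as their boxes
prescribe. Their times $\zeta$ are the $z_l$ in the lower boxes and the $2\beta-z_l$ in the upper
boxes, arranged by decreasing real part. We take \eqref{trace} as the definition of $f_n$ on the
closure of $\prod\mathcal D_\su$. Ties may be resolved in any way that respects the order
within each box.

The $f_n$ are uniformly bounded, by H\"older's inequality and stability. For a fixed order of
the letters they are holomorphic, and they are also equicontinuous. To see this, put
$H'=H-E_0$. For $\Re\zeta,\Re\zeta'\ge0$,
\[
\|(e^{-\zeta H'}-e^{-\zeta'H'})(1+H')^{-1/2}\|\le C|\zeta-\zeta'|^{1/2}.
\]
By Lem.~\ref{lr}(i), the factor $(1+H')^{1/2}$ can be moved past all letters at bounded cost. It
is finally absorbed by the first exponential in \eqref{trace}, whose time has real part at
least $2\delta$. The factors involving $E_0$ are harmless, since $1\le\tr e^{-tH}\le C_t$ up to
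$o(1)$ for each fixed rational $t$.

Suppose that two letters $l,l'$ from different boxes are tied. Their times then differ by an
imaginary number of modulus at most $r_l+r_{l'}$, whereas their supports are at distance at least
$r_l+r_{l'}+q$. By Lem.~\ref{lr}(ii), exchanging them changes $f_n$ by $o(1)$, uniformly.

It follows that a subsequence of the $f_n$ converges uniformly to a continuous function $f$,
which does not depend on how ties are resolved. It is holomorphic in $\prod\mathcal D_\su$
away from finitely many real hyperplanes, and hence everywhere, by Morera's theorem.

Now let $A_1,\dots,A_N$ be polynomials as in Step 1. Evaluate $f_n$ at $z=it$ in the boxes
reached by an even number of reflections, and at $z=-it$ in the others. Resolve the ties box
by box, using opposite orders in the upper and the lower row. Sum over the words with the
coefficients $c_\su$ in the even boxes and $\bar c_\su$ in the odd ones. The result is
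\begin{equation}\label{realtime}
\tr\big(e^{-2\delta H}\bA_{\mathbf i}^*e^{-2\beta H}\bA_{\mathbf k}\big).
\end{equation}
Here $\bA_{\mathbf k}$ is a product of $K$ factors. Each factor arises from one of the
polynomials by substituting unitaries for the symbols and possibly conjugating all
coefficients. Since the complex conjugate of a unitary representation is unitary, each factor
is a contraction. By Lem.~\ref{opform}, the limits of the matrices \eqref{realtime} satisfy
\eqref{normal} even without the factors $2$.

\smallskip\noindent
\emph{Step 3: return to Euclidean times.} For each of the finitely many words involved, replace
$it$ by a nearby point $z\in\mathcal D_\su$. By continuity, this changes the limits of
\eqref{realtime} and the vectors \eqref{vector} arbitrarily little.

The evaluation functional $\delta_z$ on $H^\infty(\mathcal D_\su)$ depends holomorphically on
$z$. A continuous linear form on $H^\infty(\mathcal D_\su)^*$ that annihilates $\delta_\tau$ for
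all rational real $\tau\in\mathcal D_\su$ must therefore annihilate every $\delta_z$. By the
Hahn--Banach theorem, there is a finite sum $\sum_lb_l\delta_{\tau_l}$ of such evaluations that
is arbitrarily close to $\delta_z$ in norm. The sum $\sum_l\bar b_l\delta_{\tau_l}$ is then
equally close to $\delta_{\bar z}$.

Replace each word $\su$ in $A_k$ by $\sum_lb_lF_\su(\tau_l)$, and call the resulting bounded
observable $F_k$. We apply the approximation successively to each of the $2K$ variables of the
bounded holomorphic functions $f$. It shows that, as $n\to\infty$, the matrices $\bG^j$ of the
family $F_k$ come arbitrarily close to the limits of \eqref{realtime}. This holds in the
modified model, and hence in the original one. So the family is normalized for large $n$.

Applied to \eqref{vector}, the same approximation shows that $\lim_nG$ is arbitrarily close to
the Gram matrix of the $\Theta_{\beta,r}(A_k)$. This proves $(*)$.
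\end{proof}

\section{The split property}\label{split}

Thermodynamic stability now yields the split property without any comparison with free
fields.

\begin{thm}(Split property)
Let $\cO\mapsto\cA(\cO)$ be a Haag--Kastler net in its vacuum representation, with a unique
vacuum vector. Suppose that it is either the net of a $\phi^4_3$ theory, or a net as in
Thm.~\ref{main} for which $\log Z(\beta,1)$ is polynomially bounded in $1/\beta$ as
$\beta\to0$. If $\cO_1,\cO_2$ are bounded open regions with
$\overline{\cO_1}\subset\cO_2$, then there is a type I factor $\mathscr N$ with
\[
\cA(\cO_1)\subset\mathscr N\subset\cA(\cO_2).
\]
\end{thm}
\begin{proof}
Buchholz, D'Antoni and Fredenhagen \cite{bdf} (see also \cite[Sec.~2]{few}) showed that such a
net is split if, for each $r$, there are $\beta_0,n>0$ with
$\nu_{\beta,r}\le\exp(\beta_0/\beta)^n$ for small $\beta$. This bound is provided by
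Thm.~\ref{main}(a) or Thm.~\ref{phi4}.
\end{proof}

\paragraph{Remark.}
For $\phi^4_3$, the Euclidean invariance and clustering that underlie these axioms are known at
weak coupling \cite{fo,dhyz}. They are not needed for Thm.~\ref{phi4}.

\appendix
\section{Appendix}

\subsection{Proof of Prop.~\ref{thermo}}\label{appA}

Denote the given mass parameter by $\mu_0$. Let $S_\mu(x)=\langle\phi(0)\phi(x)\rangle$ on
$\T$, and $\chi(\mu)=\int S_\mu$. We use the Griffiths inequalities, the Lebowitz inequality in
the form
\begin{equation}\label{leb}
0\le-\partial_\mu S_\mu\le S_\mu*S_\mu ,
\end{equation}
and the infrared bound $0\le\hat S_\mu(k)\le C|k|^{-2}$; see \cite{gj,fss}. Let $y_j$ be the point
at distance $L_j/2$ from the origin on the $j$-th axis.

\begin{lem}\label{fs}
With the normalization of Sec.~\ref{review},
\[
\log Z_\T\le\tfrac12|\T|\sum_{j=0}^2\int_{\mu_0}^\infty S_\mu(y_j)\,d\mu .
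\]
\end{lem}
\begin{proof}
Condition on the field in the planes $x_0=\pm L_0/4$. The two halves of the torus are then
independent mirror images, so the conditional mean of $\phi(0)$ has variance $S_\mu(y_0)$.

We use the Ding--Song--Sun inequality \cite{dss}, in the $\phi^4$ version given in
\cite[Sec.~2]{bd}. It states that the truncated two-point function of a ferromagnetic $\phi^4$
measure, in an arbitrary external field, is at most its value in zero field. The conditional
variance of $\phi(0)$ is therefore at most its value for Dirichlet conditions on the two planes.

Repeat this argument for the Dirichlet slab in the other two directions. By the Griffiths
inequalities, Dirichlet conditions lower the two-point function, both relative to $\T$ and
relative to a large torus $\T'$. We obtain
\[
S_\mu(0)\le S_{\mu,\T'}(0)+\sum_jS_\mu(y_j).
\]
The quantity $\log Z_\T-(|\T|/|\T'|)\log Z_{\T'}$ does not depend on the normalization of the
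weights. Its $\mu$-derivative is $-\frac12|\T|(S_\mu(0)-S_{\mu,\T'}(0))$, and it tends to $0$ as
$\mu\to\infty$ on a fixed lattice. Integrate, and let $\T'$ grow.
\end{proof}

The next lemma follows the method of \cite{bfs,bd}, with exponential weights added.

\begin{lem}\label{skel}
There is $m_1=m_1(\lambda)\ge1$ with the following property. Suppose that $m_1\le m\le1/a$ and
that all periods of $\T$ are at least $1/2m$. Put
$\mu(m)=m^2+\Sigma(\Gamma_{\T,m})-\Sigma(\Gamma_{\infty,1})$. Then $\mu(m)\le2m^2$, and at
$\mu=\mu(m)$,
\[
\chi^{-1}\ge m^2-C\lambda^2,\qquad S(x)\le Cme^{-cm|x|}\quad\text{for }|x|\ge1/4m .
\]
\end{lem}
\begin{proof}
By the method of images,
$\Gamma_{\infty,m}\le\Gamma_{\T,m}\le\Gamma_{\infty,m}+Cme^{-cm|x|}$ on the central cell. Also
$\Gamma_{\infty,m}\le\Gamma_{\infty,1}$ and $\Gamma_{\infty,1}(0)-\Gamma_{\infty,m}(0)\le Cm$. Hence
\begin{equation}\label{mum}
\mu(m)\le m^2-3\lambda\big(\Gamma_{\T,m}(0)-\Gamma_{\infty,1}(0)\big)+C\lambda^2
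\le m^2+C\lambda m+C\lambda^2,
\end{equation}
which gives the first claim.

For the others, rescale to $m=1$, so that $\lambda$ becomes $\lambda/m$ and is small. Write
$\Gamma=\Gamma_{\T,1}$ and $E=S-\Gamma$. The skeleton inequalities
\cite[(5.12)--(5.13)]{bfs}, restated in \cite[Sec.~4]{bd}, say that
\[
-54\lambda^3\,\Gamma*Q*S\le E+\big(3\lambda S(0)+\Sigma(\Gamma)\big)\Gamma*S-6\lambda^2\,\Gamma*S^3*S\le0,
\]
where $Q=S\cdot(S^2*S^2)$. With $\psi=\Gamma*\Gamma^3-\Gamma\int\Gamma^3$, they imply
\begin{equation}\label{E}
|E|\le\Big(3\lambda|E(0)|\,\Gamma+6\lambda^2|\psi|+6\lambda^2\,\Gamma*|S^3-\Gamma^3|
+54\lambda^3\,\Gamma*Q\Big)*S .
\end{equation}

For a small $\kappa>0$, the standard bounds on the lattice Green function are
$\Gamma(x)\le Ce^{-4\kappa|x|}(|x|+a)^{-1}$ and
$|\nabla\Gamma(x)|\le Ce^{-4\kappa|x|}(|x|+a)^{-2}$. Let $\|f\|_{(p)}$ be the $L^p$ norm of
$e^{\kappa|x|}f$. These norms satisfy the inequalities of H\"older and Young. We have
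$\|\Gamma\|_{(p)}\le C$ for $1\le p\le5/2$, and
$\|\Gamma(\cdot-y)-\Gamma\|_{(p)}\le C|y|^{1/4}e^{\kappa|y|}$ for $p=1,2$. Integrating the last
bound against $\Gamma(y)^3$ gives $\|\psi\|_{(1)}+\|\psi\|_{(2)}\le C$.

Put $e=\|E\|_{(1)}+\|E\|_{(\infty)}$, and suppose that $e\le1$. Then $\|S\|_{(p)}\le C$ for
$1\le p\le5/2$. It follows that $\|S^3-\Gamma^3\|_{(1)}\le C$ and
\[
\|Q\|_{(1)}\le\|S\|_{(5/2)}\|S^2\|_{(5/4)}^2\le C .
\]
The bracket in \eqref{E} thus has norm at most $C(\lambda e+\lambda^2)$ for $p=1$ and $p=2$.
Hence $e\le C(\lambda e+\lambda^2)$. Since $e$ is continuous in $\lambda$ and vanishes at
$\lambda=0$, we conclude that $e\le C\lambda^2$ for small $\lambda$. Scaling back proves the
lemma.
\end{proof}

We now estimate the integral in Lem.~\ref{fs} for the torus with periods $(\tau,1,1)$, where
$\tau$ is small and rational, and $a\to0$. There are three ranges of $\mu$.

\smallskip\noindent
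\emph{The range $\mu\ge2a^{-2}$.} The bare squared mass is at least $\mu/2$. By the Griffiths
inequalities, $S_\mu$ is bounded by the corresponding free Green function, and so
\[
S_\mu(y_j)\le2a^{-3}\mu^{-1}(1+\mu a^2/12)^{-\tau/2a}.
\]
The contribution of this range tends to $0$ with $a$.

\smallskip\noindent
\emph{The range $1/2\tau^2\le\mu\le2a^{-2}$.} Take $m=(\mu/2)^{1/2}$ in Lem.~\ref{skel}. Then
$S_\mu(y_j)\le S_{\mu(m)}(y_j)\le Cme^{-cm\tau}$. Since $|\T|=\tau$, this range contributes at
most $C\tau^{-2}$.

\smallskip\noindent
\emph{The range $\mu_0\le\mu\le1/2\tau^2$.} Take $m=1/2\tau$ and $\bar\mu=\mu(m)$. Keeping only
the two nearest images in the time direction, we get
\[
\liminf_{a\to0}\big(\Gamma_{\T,m}(0)-\Gamma_{\infty,1}(0)\big)\ge\frac{2e^{-1/2}-\frac12}{4\pi\tau}>0 .
\]
By \eqref{mum} and Lem.~\ref{skel},
\[
\chi(\bar\mu)^{-1}-\bar\mu\ge c\lambda/\tau-C\lambda^2\ge1-\mu_0
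\]
for small $\tau$. In physical terms, the thermal mass dominates $\mu_0$, whatever its sign.

Inequality \eqref{leb} gives $\partial_\mu\chi^{-1}\le1$. Hence $\chi(\mu)^{-1}\ge1+w$ for
$\mu\le\bar\mu$, where $w=\mu-\mu_0\ge0$. Together with the infrared bound, this yields
$\hat S_\mu(k)\le C(|k|^2+1+w)^{-1}$. We sum over the momenta $k$ of $\T$, separating $k_0=0$
from $k_0\ne0$, and obtain
\[
|\T|\int S_\mu^2=\sum_k\hat S_\mu(k)^2\le\frac C{1+w}+C\tau^2 .
\]
By \eqref{leb}, $-\partial_\mu S_\mu(y_j)\le\int S_\mu^2$. By Lem.~\ref{skel},
$S_\mu(y_j)\le C/\tau$ for $\mu\ge\bar\mu$. So the range contributes at most
\[
C\tau^{-2}+C\int_0^{C\tau^{-2}}w\Big(\frac1{1+w}+\tau^2\Big)dw\le C\tau^{-2}.
\]

\smallskip
Thus $\log Z(\tau,1)\le C\tau^{-2}$ for small rational $\tau$. As $\beta^{-1}\log Z(\beta,1)$ is
nonincreasing, this proves stability and the stated bound.

Finally, let $\mu_0\ge2m_1^2$ and consider periods $(\beta,L,L)$ with $1\le\beta\le L$. The
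estimates of the first two ranges then cover the whole integral in Lem.~\ref{fs}. They give
$\log Z(\beta,L)\le C\beta L^2e^{-c\beta}$, so that $\sigma_0=0$. \qed

\subsection{Proof of Lem.~\ref{lr}}\label{appB}

We work in lattice units. Up to a constant factor, the transfer matrix is
\[
T=e^{-W/2}e^{-\pi^2/2}e^{-W/2},\qquad
W=\tfrac12\sum_{\langle xy\rangle}(\varphi_x-\varphi_y)^2+\sum_x\tilde U(\varphi_x),
\]
where $\pi_x=-i\partial/\partial\varphi_x$ and $\pi^2=\sum_x\pi_x^2$. It is positive, injective
and of trace class. Let $h=-\log(T/\|T\|)=a(H-E_0)$. Let $V=e^{i\sum\gamma_x\varphi_x}$; the
operator $u(g)$ corresponds to $\gamma_x=a^{3/2}g(x)$.

\smallskip\noindent
\emph{Energy bounds.} With $B_\pm=e^{-(\pi\pm\gamma)^2/4}e^{-W/2}$, we have $B_+^*B_+=V^*TV$,
$\|B_-\|^2=\|T\|$ and $T=e^{\gamma^2/2}B_-^*B_+$. Hence
$T^2\le e^{\gamma^2}\|T\|\,V^*TV$. Operator monotonicity of the logarithm gives
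\begin{equation}\label{energy}
V^*hV\le2h+\gamma^2,
\end{equation}
which is (i). In the same way, $T\le e^{-W}$ shows that $\varphi_x(1+h)^{-1/2}$ is bounded, with a
bound that may depend on $a$.

\smallskip\noindent
\emph{The equation of motion.} Commuting $\varphi_x$ through the three factors of $T$ gives
$T\varphi_x=(\varphi_x+i\pi_x+\frac12\partial_xW)T$. Take matrix elements of this identity and of
its adjoint between eigenvectors of $h$, and let $E$ be the left eigenvalue minus the right one.
We find
\[
2(\cosh E-1)\varphi=(-\Delta+a^{1/3})\varphi+J,\qquad\pi=i\sinh E\,\varphi ,
\]
where $J_x=\int ik\,e^{ik\varphi_x}\varsigma(dk)$ is bounded.

Now take the spatial Fourier transform, with momentum $\mathbf k$, and define $\omega$ by
\[
\sinh^2(\omega/2)=\tfrac14a^{1/3}+\sum_j\sin^2(\mathbf k_j/2).
\]
Then $\hat J=2(\cosh E-\cosh\omega)\hat\varphi$. The time evolution
$X(t)=e^{ith}Xe^{-ith}$ multiplies matrix elements by $e^{itE}$. A direct calculation verifies
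\begin{equation}\label{eom}
\hat\varphi(t)=\cos\omega t\,\hat\varphi+\frac{\sin\omega t}{\sinh\omega}\,\hat\pi
+\Big(\int_0^t\frac{\sin\omega(t-t')}{\omega}e^{it'E}dt'\,R_1+\frac{\sin\omega t}{\omega}R_2\Big)\hat J,
\end{equation}
with
\[
R_1=\frac{\omega^2-E^2}{2(\cosh E-\cosh\omega)},\qquad
R_2=i\,\frac{E-\omega\sinh E/\sinh\omega}{2(\cosh E-\cosh\omega)} .
\]

Let $\omega$ be bounded, with $|\Im\omega|\le1/2$. The functions $R_1$ and
$R_2+\frac{i\omega}{2\sinh\omega}\tanh E$ are then holomorphic for $|\Im E|\le5/4$, and they decay
exponentially in $\Re E$. Also,
$2\tanh E=\int\sin(E\tau)/\sinh(\pi\tau/2)\,d\tau$. So $R_1$ and $R_2$ have the form
$\int e^{iE\tau}\check R(\tau)d\tau$, with kernels bounded by $Ce^{-|\tau|}$ and
$Ce^{-|\tau|}/|\tau|$ respectively. The second integral is a principal value.

All coefficients in \eqref{eom} are even in $\omega$, and hence analytic in $\mathbf k$. Shift one
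component of $\mathbf k$ by $\pm i\kappa'$. The function
$2(\Im\sqrt z)^2=|z|-\Re z$ does not increase when a positive number is added to $z$.
Therefore
\[
|\sin(\Im\omega/2)|\le|\Im\sinh(\omega/2)|\le\sinh(\kappa'/2),
\]
and so $|\Im\omega|\le\kappa'+O(\kappa'^3)$. Given $v>1$, we can thus choose small
$0<\kappa<\kappa'$ and $\Lambda<v\kappa<1/2$ such that $|\Im\omega|\le\Lambda$ on the shifted contours.

Transforming \eqref{eom} back to position space, we get
\begin{equation}\label{kernel}
\varphi_x(t)=\sum_y\Big(k^0_t(x-y)\varphi_y+k^1_t(x-y)\pi_y
+\int k^2_t(x-y,\tau)J_y(\tau)\,d\tau\Big).
\end{equation}
Let $w(t)=\min(1,|t|^{1/2})e^{v\kappa|t|}$. The bound
$|\sin(\omega t)/\omega|\le|t|e^{\Lambda|t|}$ and the bounds on $\check R_1,\check R_2$ give
\begin{equation}\label{kbound}
|k^1_t(x)|+\int|k^2_t(x,\tau)|\,w(\tau)\,d\tau\le Ce^{-\kappa'|x|}w(t),
\end{equation}
with $C$ independent of $a$.

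So far \eqref{kernel} holds between eigenvectors. It extends by continuity to an eigenvector on
one side and a vector in the domain of $h^{1/2}$ on the other. Indeed, eigenvectors lie in the
domain of $\pi_y$, and the matrix elements of $J_y(\tau)$ are H\"older continuous in $\tau$ with
exponent $1/2$. By \eqref{energy}, $V$ preserves the domain of $h^{1/2}$. We may therefore take
the commutator of \eqref{kernel} with $V$.

\smallskip\noindent
\emph{The commutator bound.} For $b\ge1+\gamma^2$, put $I=(1+h/b)^{1/2}$ and
$\|X\|_b=\|I^{-1}XI^{-1}\|$. By \eqref{energy},
$\|Ie^{ik\varphi_x(\tau)}I^{-1}\|^2\le2+k^2$. From \eqref{weak} and the identity
\[
[e^{ik\varphi},V]=ik\int_0^1e^{i\vartheta k\varphi}[\varphi,V]e^{i(1-\vartheta)k\varphi}d\vartheta
\]
we obtain
\begin{equation}\label{small}
\|[J_x(\tau),V]\|_b\le Ca^{1/3}\|[\varphi_x(\tau),V]\|_b .
\end{equation}
Define
\[
\mathcal Q=\sup_{x,\,t\ne0}\frac{e^{\kappa\dist(x,\supp\gamma)}}{w(t)}\,\|[\varphi_x(t),V]\|_b .
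\]
This number is finite. The lattice is finite, the operators $\varphi_xI^{-1}$ and $IV^{\pm1}I^{-1}$
are bounded, $\|(e^{ith}-1)I^{-1}\|=O(|t|^{1/2})$, and the commutator vanishes at $t=0$. The last
fact also makes the principal value integral converge absolutely once the commutator is taken.

Since $[\varphi_y,V]=0$ and $[\pi_y,V]=\gamma_yV$, the estimates
\eqref{kernel}--\eqref{small} give
\[
\mathcal Q\le C\max|\gamma|+Ca^{1/3}\mathcal Q .
\]
For small $a$, therefore, $\mathcal Q\le C\max|\gamma|$, uniformly in $b$. Letting $b\to\infty$, we
arrive at the operator norm bound
\[
\|[\varphi_x(t),V]\|\le C\max|\gamma|\;e^{\kappa(v|t|-\dist(x,\supp\gamma))}.
\]
In physical units this implies
\[
\|[u(g,t),u(g')]\|\le C_{g,g'}\exp\Big(\frac\kappa a\big(v|t|-\dist(\supp g,\supp g')\big)\Big).
\]
As $v>1$ was arbitrary, (ii) follows. \qed

\subsection{Nuclear maps}\label{nuc}

Let $0<p\le1$. A linear map $\Theta$ between Banach spaces is \emph{$p$-nuclear} if it can be
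written as $\Theta(A)=\sum_N\ell_N(A)e_N$, with bounded functionals $\ell_N$ and vectors $e_N$
such that $\sum_N\|\ell_N\|^p\|e_N\|^p<\infty$. The infimum of this sum over all such
representations is $\|\Theta\|_p^p$. The same definition is used for $p>1$, and
$\|\Theta\|_p$ is nonincreasing in $p$. For $p=1$ one speaks of a nuclear map, and
$\|\Theta\|_1$ is its nuclearity index.

\end{document}
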